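\documentclass[10pt,oneside]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\qed}{\rule{1.5mm}{1.5mm}\vspace*{2mm}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE\textbf{Global approximation of analytic sets\\[1mm] by algebraic sets}}\vspace*{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small\textbf{Abstract.} We prove that every purely dimensional analytic subset of $\C^n$, or of a contractible Runge domain in $\C^n$, is a limit of algebraic sets of the same dimension. In an arbitrary Runge domain this is true for sets of dimension at most $n/2$, and the bound is sharp. A submanifold of a Runge domain is a limit of nonsingular algebraic sets if and only if its Pontryagin--Thom map is null-homotopic on compact sets.}

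\section{Introduction}\label{intro}

Let $\Omega$ be a Runge domain in $\C^n$ and let $X$ be an analytic subset of $\Omega$ of pure codimension $p\geq 1$. We call $X$ a \emph{limit of algebraic sets} if there are algebraic sets $X_\nu\subset\C^n$ of pure codimension $p$ such that $X_\nu\cap\Omega$ converges to $X$ in the sense of holomorphic chains. Our purpose is to prove the following counterparts of the Oka--Weil theorem.\vspace*{2mm}\\
(A) If $\Omega$ is contractible, for instance if it is convex or equal to $\C^n$, then every such $X$ is a limit of algebraic sets. If $2p\geq n$, this holds in every Runge domain (Theorem \ref{approx}). For each pair $n,p$ with $2p<n$ it fails in some Runge domain (Example \ref{ex1}).\vspace*{1mm}\\
(B) In both cases of (A), on a given compact set, equations of degree $d$ suffice to reach accuracy $C\theta^d$ with $\theta<1$ (Theorem \ref{rate}).\vspace*{1mm}\\
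(C) A submanifold $X$ of any Runge domain $\Omega$ is a limit of \emph{nonsingular} algebraic sets if and only if its Pontryagin--Thom map $\Omega\to MU(p)$ is null-homotopic on compact sets (Theorem \ref{smooth}). In particular, every closed complex submanifold of $\C^n$ is such a limit.\vspace*{2mm}

Bilski and Scheiblechner \cite{BS} name the approximation of analytic sets by algebraic or Nash sets as the motivation for their local algorithm. They also point out the difficulty: if $X$ is not a complete intersection, a perturbation of its defining functions lowers the dimension. For Nash sets, that is, for branches of algebraic sets, the global problem was solved by Adamus and Bilski \cite{AB} by means of Lempert's theorem \cite{Lem} (see also \cite{DLS}). The remaining branches of the algebraic set may, however, pass through the compact set on which one approximates. Bilski removed them when there is a free direction in which they can be pushed. He treated subsets of $U\times\C^p$ with proper projection onto $U$ in \cite{B1}, which gives local algebraic approximation, and subsets of $\C^{n-1}\times\{0\}$ in \cite{B2}. To our knowledge the general problem has remained open even for $\Omega=\C^n$. A statement of type (B) was obtained for hypersurfaces by Denkowska and Denkowski \cite{DD}. The real problem analogous to (C), for compact submanifolds of $\mathbf{R}^n$, was recently solved by Banecki \cite{Ba}.

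We deduce (A) and (B) from a description of $X$ which is stable under perturbation (Theorem \ref{main}). Under a purely topological assumption, on every relatively compact subset of $\Omega$ we have
$$X=\psi^{-1}(V),$$
where $\psi$ is a holomorphic map into some $\C^N$ and $V\subset\C^N$ is an algebraic set \emph{of the same codimension $p$}. The components of $\psi$ are subject to no relations, so they may simply be replaced by polynomials. For $p=1$ such a description amounts to a solution of the second Cousin problem.

Here is the idea of the proof. N\'eron desingularization, used as in \cite{Lem}, gives $X=\phi^{-1}(Z)$, where $\phi$ maps into an algebraic manifold $M$ with equations $F(y)=0$ and $Z\subset M$ has codimension $p$. There may be no nonconstant polynomial maps into $M$. But the equations $F(y)=0$ are needed only near $Z$, so we relax them to
$$F(y)=A\,g(y),$$
where $g$ is a column of generators of the square of the ideal of $Z$, and $A$ is a matrix of new variables. Away from $Z$ the relaxed equations put no restriction on $y$. The main point (Proposition \ref{spray}) is that the manifold $Y$ which they define has a dominating algebraic spray, whatever $M$ and $Z$ are. By Gromov's Oka principle, only a topological obstruction to polynomial approximation then remains.

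Several ingredients come from elsewhere. The manifold $Y$ is a model of the quotient $M/(M\setminus Z)$ of Morel and Voevodsky \cite{MV}, in the way that affine quadrics are models of spheres in \cite{ADF}. The projection used to construct the spray is that of the presentation lemma of Quillen and Gabber (see \cite{CHK}). The composition of sprays is due to Gromov \cite{Gr} and was applied to algebraic approximation by Forstneri\v c \cite{F1}. Unlike the method of \cite{BS}, ours is not an algorithm. Also, for singular sets in an arbitrary Runge domain we obtain only a sufficient condition.

Section \ref{prel} collects the facts on chains, sprays and homotopy that we need. The main theorem is proved in Section \ref{secmain}. Accuracy of approximation, submanifolds and examples are treated in Sections \ref{secrate}, \ref{secsmooth} and \ref{secex}.

\section{Preliminaries}\label{prel}
\subsection{Analytic sets and convergence of chains}

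Stein manifolds and affine algebraic manifolds are connected, and a Runge domain is a domain of holomorphy on which polynomials are dense. Throughout, $\Omega$ is a Stein manifold of dimension $n$ and $X\subset\Omega$ is a nonempty closed analytic subset of pure codimension $p\geq1$, with full ideal sheaf $\II_X$. For a holomorphic map $\phi$ and an ideal $I$, we denote by $\phi^*I$ the ideal sheaf generated by the functions $f\circ\phi$, $f\in I$. We write $\phi^*B=X$ if $\phi^*\II_B=\II_X$; this implies $\phi^{-1}(B)=X$.

Analytic sets $X_\nu$ of pure codimension $p$ converge to $X$ in the sense of chains if:\vspace*{1mm}\\
(c1) a compact set disjoint from $X$ meets only finitely many $X_\nu$,\\
(c2) near each regular point of $X$, in suitable coordinates, $X$ and almost all $X_\nu$ are graphs of holomorphic maps, the latter converging to the former.\vspace*{1mm}\\
This is the convergence used in \cite{AB}, \cite{B1}, all multiplicities being one. It is equivalent to weak convergence of the currents of integration (\cite{Ch}, pp. 141, 206--207). Weak convergence of positive currents is metrizable. Hence, to approximate $X$ in $\Omega$ it is enough to approximate it in every open $\Omega_0\Subset\Omega$.

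\begin{lemma}\label{stab}
Let $V$ be an analytic subset of pure codimension $p$ of a complex manifold, and let $\psi^*V=X$. If $a\in\mathrm{Reg}(X)$, then $\psi(a)\in\mathrm{Reg}(V)$ and $\psi$ is transverse to $V$ at $a$. If holomorphic maps $\psi_\nu$ converge to $\psi$ locally uniformly and the sets $\psi_\nu^{-1}(V)$ have pure codimension $p$, then these sets converge to $X$ in the sense of chains.
\end{lemma}
\textit{Proof.} There are germs $Q_1,\ldots,Q_p\in\II_{V,\psi(a)}$ such that the $Q_i\circ\psi$ have independent differentials at $a$. The $Q_i$ define a smooth germ of codimension $p$ containing the germ of $V$, and therefore equal to it. This proves the first assertion, and (c2) follows by the Implicit Function Theorem. Condition (c1) holds because $V$ is closed.\qed

We shall also use the following elementary fact.\vspace*{1mm}\\
(P) If $\Sigma\subset\C^N$ is algebraic of codimension at least $2$ and $y\notin\Sigma$, then for generic $v\in\C^N$ there is a polynomial $h$, constant on the lines parallel to $v$, with $h|_\Sigma=0$ and $h(y)\neq0$.\vspace*{1mm}\\
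Indeed, a generic projective line through $y$ misses the projective closure of $\Sigma$. The projection along its direction $v$ is then proper on $\Sigma$, and separates $y$ from $\Sigma$.

\subsection{Solutions of algebraic equations}

\begin{theorem}\label{pop}
Let $f$ be a holomorphic map from $\Omega$ to an affine algebraic set $W$ and let $U\Subset\Omega$ be a domain. Then there are an affine algebraic manifold $M$, a holomorphic map $\phi:U\to M$ and a regular map $\beta:M\to W$ such that $f|_U=\beta\circ\phi$.
\end{theorem}
This is the form of general N\'eron desingularization which underlies \cite{Lem}. To obtain it, embed $\Omega$ properly in a Euclidean space and let $K\supset U$ be its intersection with a closed ball. The ring $\OO(K)$ is Noetherian \cite{Fr} and regular. By Popescu's theorem \cite{Po} it is a filtered colimit of smooth $\C$-algebras, and $f^*:\C[W]\to\OO(K)$ factors through one of them.

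\subsection{Sprays}

Let $Y$ be an affine algebraic manifold. A \emph{dominating spray} on $Y$ is a regular map $s:Y\times\C^r\to Y$ such that, for every $x\in Y$, we have $s(x,0)=x$ and $s(x,\cdot)$ is a submersion at $0$. We use Gromov's Oka principle in the following form (\cite{Gr}; see also \cite{F2}, Chapter 5).

\begin{theorem}\label{gromov}
If $Y$ has a dominating spray, then any two homotopic holomorphic maps from a Stein manifold to $Y$ are homotopic through holomorphic maps.
\end{theorem}

A \emph{local spray} at $b\in Y$ is a regular map $s:Y'\times\C\to Y$ with $s(x,0)=x$, where $Y'$ is a Zariski open neighborhood of $b$. Its \emph{velocity} is $\frac{\partial s}{\partial t}(b,0)$. The next two lemmas go back to \cite{Gr} and \cite{F1}.

\begin{lemma}\label{local}
If the velocities of local sprays at $b$ span $T_bY$ for every $b\in Y$, then $Y$ has a dominating spray.
\end{lemma}
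\textit{Proof.} Let $s$ be a local spray at $b$. We may assume that $Y'=\{h\neq0\}$ with $h\in\C[Y]$. In affine coordinates $s(x,t)=x+\sum_{j\geq1}a_j(x)t^j$, where the $a_j$ have components in $\C[Y][1/h]$. For large $k$ the map $s(x,h(x)^kt)$ is regular on $Y\times\C$. It takes values in $Y$ by density, and its velocity at $b$ is a nonzero multiple of that of $s$. By Noetherianity, finitely many maps $s_1,\ldots,s_r$ of this kind have velocities spanning every tangent space. The map $s_r(\cdots s_2(s_1(x,t_1),t_2)\cdots,t_r)$ is a dominating spray.\qed

\begin{lemma}\label{factor}
Let $Y$ have a dominating spray and let $B\subset Y$ be algebraic of pure codimension $p$. Let $\phi:U\to Y$ be a null-homotopic holomorphic map from a Stein manifold, and let $U_0\Subset U$ be open. Then there are an algebraic set $V\subset\C^N$ of pure codimension $p$, a linear subspace $\Lambda\subset\C^N$ and a holomorphic map $\psi:U_0\to\Lambda$ such that $\psi^*\II_V=\phi^*\II_B$ on $U_0$. If $B$ is nonsingular, then $\Lambda\cap\mathrm{Sing}(V)=\emptyset$.
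\end{lemma}
\textit{Proof.} Let $s$ be the spray. Since $Y$ is Stein, the kernel of $\frac{\partial s}{\partial v}(x,0)$ has a holomorphic complement $E$ in $Y\times\C^r$. The map $(x,v)\mapsto(x,s(x,v))$ takes a neighborhood of the zero section of $E$ biholomorphically onto a neighborhood of the diagonal in $Y\times Y$. By Theorem \ref{gromov}, $\phi$ is joined to a constant by a homotopy of holomorphic maps. Subdividing it finely, we obtain holomorphic maps $\phi_0,\ldots,\phi_l=\phi$, with $\phi_0$ constant, and holomorphic maps $\xi_i:U_0\to\C^r$ such that $\phi_i=s(\phi_{i-1},\xi_i)$ on $U_0$. Put
$$\sigma_0=\phi_0,\qquad \sigma_i(v_1,\ldots,v_i)=s(\sigma_{i-1}(v_1,\ldots,v_{i-1}),v_i).$$
Let $\sigma=\sigma_{l+1}:\C^N\to Y$, $\Lambda=\{v_{l+1}=0\}$ and $\psi=(\xi_1,\ldots,\xi_l,0)$. Then $\phi=\sigma\circ\psi$ on $U_0$. The Zariski open set $O$ on which $\sigma$ is a submersion contains $\Lambda$. Let $V$ be the closure of $O\cap\sigma^{-1}(B)$. It has pure codimension $p$, and $\II_V=\sigma^*\II_B$ on $O$. Both assertions follow.\qed

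\subsection{Inessential sets}

For a domain $U\subset\Omega$, let $\mathrm{Cone}(U,X)$ be the space obtained by attaching to $U$ the cone over $U\setminus X$. We say that $X$ is \emph{inessential} in $\Omega$ if every compact $K\subset\Omega$ lies in a domain $U\Subset\Omega$ such that the inclusion $K\to\mathrm{Cone}(U,X)$ is null-homotopic. For such $K$ and $U$ we have:\vspace*{1mm}\\
(N) a continuous map on $U$ which is null-homotopic on $U\setminus X$ is null-homotopic on $K$,\vspace*{1mm}\\
because such a map extends to $\mathrm{Cone}(U,X)$.

\begin{lemma}\label{obstr}
Let $k\geq2$. Suppose that $H_j(\Omega,\Z)=0$ for $j\geq k$ and that $H_{k-1}(\Omega,\Z)$ has no torsion. Then every compact $K\subset\Omega$ lies in a compact polyhedron $K'\subset\Omega$ such that every continuous map from $K'$ to a $(k-1)$-connected space is null-homotopic on $K$.
\end{lemma}
\textit{Proof.} Choose compact polyhedra $K\subset K_1\subset K_2\subset\cdots$ in $\Omega$ such that $H_j(K_i)\to H_j(K_{i+1})$ is zero for $j\geq k$ and kills the torsion for $j=k-1$. In the latter case the map factors through a free group. By the Universal Coefficient Theorem, $H^j(K_{i+2},G)\to H^j(K_i,G)$ is zero for all $j\geq k$ and all abelian groups $G$. So, for $j\geq k$, a map from $K_{i+2}$ to a $(j-1)$-connected space lifts on $K_i$ to the $j$-connected cover of that space. Take $K'=K_{4n+1}$. The restriction of the given map to $K_1$ then factors through a $2n$-connected space, and $\dim K_1\leq 2n$.\qed

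By a theorem of Andreotti and Narasimhan \cite{AN}, a Runge domain in $\C^n$ satisfies the hypotheses of Lemma \ref{obstr} for every $k\geq n$.

\begin{corollary}\label{iness}
The set $X$ is inessential in each of the following cases:\\
(a) every compact subset of $\Omega$ can be moved off $X$ by a homotopy in $\Omega$ (for instance, $\Omega$ is contractible),\\
(b) $H_j(\Omega,\Z)=0$ for $j\geq 2p$ and $H_{2p-1}(\Omega,\Z)$ has no torsion,\\
(c) $\Omega$ is a Runge domain in $\C^n$ and $2p\geq n$.
\end{corollary}
\textit{Proof.} In case (a), take $U$ containing the image of the homotopy. For (b), note that the pair $(U,U\setminus X)$ is $(2p-1)$-connected by general position. Hence so is $\mathrm{Cone}(U,X)$, and it suffices to take $U\supset K'$, with $K'$ from Lemma \ref{obstr}. Case (c) is contained in (b).\qed

The sets considered in \cite{B1} and \cite{B2} satisfy (a), as one sees by translating in the free direction.

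\section{Approximation}
\subsection{The main theorem}\label{secmain}

\begin{theorem}\label{main}
Let $X$ be an inessential analytic subset of pure codimension $p$ of a Stein manifold $\Omega$. Then for every open $\Omega_0\Subset\Omega$ there are an algebraic set $V\subset\C^N$ of pure codimension $p$ and a holomorphic map $\psi:\Omega_0\to\C^N$ such that $\psi^*V=X\cap\Omega_0$.
\end{theorem}

\begin{theorem}\label{approx}
Every inessential analytic subset of pure codimension $p$ of a Runge domain $\Omega\subset\C^n$ is a limit of algebraic sets. In particular, all analytic subsets of $\Omega$ of pure codimension $p$ are limits of algebraic sets if $\Omega$ is contractible or if $2p\geq n$.
\end{theorem}

The proof of Theorem \ref{main} has three parts. In part 1 we obtain the required description with $\C^N$ replaced by some algebraic manifold $M$. In part 2 we enlarge $M$ to the manifold $Y$, and in part 3 we construct a spray on $Y$. The topological assumption enters only at the end.\vspace*{2mm}

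\noindent\textit{Part 1.} The equations in the next proof are a variant of those used in \cite{AB}.

\begin{lemma}\label{present}
Let $U\Subset\Omega$ be a domain meeting $X$. There are an affine algebraic manifold $M$, an algebraic set $Z\subset M$ of pure codimension $p$ and a holomorphic map $\phi:U\to M$ such that $\phi^*Z=X\cap U$.
\end{lemma}
\textit{Proof.} On each of the finitely many irreducible components of $X$ meeting $U$, choose a point $a_i\in\mathrm{Reg}(X)$. By Cartan's theorems there are global sections $f_1,\ldots,f_r$ of $\II_X$ which generate it on $U$, with $df_1\wedge\cdots\wedge df_p\neq0$ at each $a_i$. The coherent ideal sheaf $(f_1,\ldots,f_p):\II_X$ contains $1$ at each $a_i$, so it has a global section $h$ vanishing at none of these points. Thus
\begin{equation}\label{rel}
hf_j=\sum_{k=1}^p c_{jk}f_k,\qquad j=1,\ldots,r,
\end{equation}
for some $c_{jk}\in\OO(\Omega)$. Theorem \ref{pop} gives $\phi:U\to M$ and regular functions $\tilde f_j,\tilde h,\tilde c_{jk}$ on $M$ which satisfy (\ref{rel}) and whose compositions with $\phi$ are $f_j,h,c_{jk}$. By (\ref{rel}), the set
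$$Z^\circ=\{\tilde f_1=\cdots=\tilde f_r=0,\ \ \tilde h\,d\tilde f_1\wedge\cdots\wedge d\tilde f_p\neq0\}$$
is a Zariski locally closed submanifold of $M$ of codimension $p$. Let $Z$ be its closure. The points at which $h\,df_1\wedge\cdots\wedge df_p\neq0$ are dense in $X\cap U$, and $\phi$ maps them into $Z^\circ$. Hence $\phi(X\cap U)\subset Z$, that is, $\phi^*\II_Z\subset\II_X$. The opposite inclusion holds because the $\tilde f_j$ vanish on $Z$.\qed

\noindent\textit{Part 2.} Let $M$ be any affine algebraic manifold and let $Z\subset M$ be algebraic of pure codimension $p\geq1$. Replace $M$ by the total space of its normal bundle in an affine space, and $Z$ by its preimage. Maps into the old $M$ are composed with the zero section, which does not change the pullback of $\II_Z$. Now the tangent bundle of $M$ is algebraically trivial. So its normal bundle in any affine embedding becomes trivial when sufficiently many coordinates are added. We may therefore assume that, for a number $q$ which can be taken as large as we wish:\vspace*{1mm}\\
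(m1) $M\subset\C^q_y$, and the last coordinate $w=y_q$ vanishes on $M$,\\
(m2) there is a polynomial map $F:\C^q\to\C^c$, $c=q-\dim M$, which vanishes on $M$ and is a submersion at every point of $M$.\vspace*{1mm}\\
The components of $F$ generate the ideal of $M$ near $M$.

Let $I\subset\C[y]$ be the ideal of $Z$ and put $I_0=I\cap\C[y_1,\ldots,y_{q-1}]$, so that $I$ is generated by $I_0$ and $w$. Let $g$ be a column of $m$ generators of $I^2$. For $y\in\C^q$ and a matrix $A\in\C^{c\times m}$ define
$$\Phi(y,A)=F(y)-Ag(y),\qquad Y=\Phi^{-1}(0),\qquad B=Z\times\C^{c\times m}\subset Y.$$
Let $\iota:M\to Y$ be given by $\iota(y)=(y,0)$. These objects have the following properties.\vspace*{1mm}\\
(y1) The projection $Y\setminus B\to\C^q\setminus Z$ is a locally trivial bundle of affine spaces, hence a homotopy equivalence.\\
(y2) $Y$ is an affine algebraic manifold and $B$ has pure codimension $p$ in $Y$. The ideal of $B$ in $Y$ is generated by $I$, and $\iota^*B=Z$.\\
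(y3) The restriction of $\iota$ to $M\setminus Z$ is null-homotopic.\\
(y4) Near $B$, the ideal of $B$ in $Y$ is generated by $I_0$.\vspace*{1mm}

Property (y1) holds because $g(y)\neq0$ for $y\notin Z$. For the same reason $\Phi$ is a submersion where $y\notin Z$. Where $y\in Z$, both $g$ and $dg$ vanish, so $d\Phi=dF$ is surjective. Thus $Y$ is smooth of pure dimension $\dim M+cm$, and $B$ has pure codimension $p$. By (y1), the dense subset $Y\setminus B$ is connected. Moreover $\C[y,A]/(\Phi,I)=\C[Z][A]$ is reduced, which completes (y2). By (m1), the segments joining the points of $M\setminus Z$ to $(0,\ldots,0,1)$ miss $Z$, so (y3) follows from (y1). Finally, in the local ring of $Y$ at a point of $B$ we have $w\in(F)\subset(I^2)$, and Nakayama's Lemma gives (y4).

The next lemma turns approximate solutions of $\Phi=0$ into exact ones. It holds both in the algebraic and in the holomorphic category.

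\begin{lemma}\label{correct}
Let $S$ be an affine algebraic manifold (respectively, a Stein manifold) and let $J$ be a coherent ideal sheaf on $S$ with zero set $\Gamma$. Let $t:S\to\C$ and $\zeta=(y,A):S\to\C^q\times\C^{c\times m}$ be regular (respectively, holomorphic) maps such that:\\
(1) $y^*I+J^2=J$,\\
(2) the components of $\Phi\circ\zeta$ are sections of $tJ^3$,\\
(3) every common zero of $t$ and $y^*I_0$ lies in $\Gamma$.\\
Then there is a regular (respectively, holomorphic) map $\zeta':S\to Y$ such that $\zeta'\equiv\zeta \bmod tJ$ and $(\zeta')^*\II_B=J$.
\end{lemma}
\textit{Proof.} Consider a point of $\Gamma$. By (1), $y$ maps it into $Z$. By (1) and (2), the components of $F\circ y$ belong to $J^2$. Since $w\in(F)$ near $M$, also $w\circ y\in J^2$ at this point. Hence $y^*I_0+J^2=J$ there, and $y^*I_0=J$ by Nakayama's Lemma. The last equality persists in a neighborhood of $\Gamma$. So the zero set of $y^*I_0$ is the disjoint union of $\Gamma$ and a closed subvariety $\Gamma'$.

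By (3), the sheaf $tJ^3$ has no zeros on $\Gamma'$. As $S$ is affine (Stein), this sheaf has a global section $\eta$ equal to $1-w\circ y$ on $\Gamma'$. Put $y'=y+(0,\ldots,0,\eta)$. Then $(y')^*I_0=y^*I_0$, and $w\circ y'$ is a section of $J$ equal to $1$ on $\Gamma'$. Therefore $(y')^*I=J$ on all of $S$, and the components of $g\circ y'$ generate $J^2$.

The components of $\Phi(y',A)$ are still sections of $tJ^3=tJ\cdot J^2$. Again because $S$ is affine (Stein), $\Phi(y',A)=A'g(y')$ for a matrix $A'$ of global sections of $tJ$. The map $\zeta'=(y',A+A')$ has the required properties.\qed

\noindent\textit{Part 3.} We come to the main step.

\begin{proposition}\label{spray}
The manifold $Y$ has a dominating spray.
\end{proposition}
\textit{Proof.} We verify the hypothesis of Lemma \ref{local} at a point $b\in Y$.

First let $b\notin B$. The differential at $b$ of the projection $Y\to\C^q$ is surjective, and $Z$ has codimension at least $2$ in $\C^q$. So for a generic vector $(v,A_1)\in T_bY$, fact (P) gives a polynomial $h$ which is constant along $v$, vanishes on $Z$, and does not vanish at the projection of $b$. Let $Y'=\{(y,A)\in Y:h(y)\neq0\}$. The column $g(y+tv)$ has no zeros on the affine manifold $Y'\times\C$. Hence there is a row $\gamma$ of regular functions with $\gamma\,g(y+tv)=1$. Put $\Delta=\Phi(y+tv,A+tA_1)$ and
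$$s((y,A),t)=(y+tv,\ A+tA_1+\Delta\gamma).$$
Then $\Phi\circ s=0$. Moreover $\Delta=0$ for $t=0$, and $\frac{\partial\Delta}{\partial t}(b,0)=0$. So $s$ is a local spray with velocity $(v,A_1)$.

Now let $b\in B$, and put $\ell=\dim Y$. We shall find coordinates near $B$ in which translation makes sense along an infinitesimal neighborhood of $B$, and then apply Lemma \ref{correct}.

Let $L:\C^q\times\C^{c\times m}\to\C^{\ell-1}$ be a generic linear map. Since $\dim B\leq\ell-1$, the restriction $L|_B$ is finite. Also, $L|_Y$ is a submersion at every point of its fiber through $b$. At $b$ this is clear. At the other points it follows from Sard's Theorem, because $(x,L)\mapsto L(x-b)$ is a submersion for $x\in Y\setminus\{b\}$. The lines $\ker L\cap T_bY$ obtained in this way span $T_bY$. It is therefore enough to find a local spray whose velocity spans $\ker L\cap T_bY$.

Let $\Sigma$ be the finite set $B\cap L^{-1}(L(b))$. Choose a linear form $u$ which is injective on $\Sigma$ and nonzero on each of the lines $\ker L\cap T_xY$, $x\in\Sigma$. Then
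$$\pi=(L,u):Y\to\C^{\ell-1}\times\C$$
is injective on $\Sigma$ and \'etale at its points. Thus $u$ generates the algebra of the scheme-theoretic fiber of $L|_B$ over $L(b)$. By Nakayama's Lemma and the finiteness of $L|_B$, there is an affine Zariski open neighborhood $D$ of $L(b)$ with the following property. Writing $Y_D=Y\cap L^{-1}(D)$ and $B_D=B\cap Y_D$, the map $\pi$ is \'etale along $B_D$ and maps $B_D$ isomorphically onto a closed subvariety $C$ of $D\times\C$.

Let $\mathfrak b\subset\C[Y_D]$ and $\mathfrak c\subset\C[D\times\C]$ be the ideals of $B_D$ and $C$. By the property just stated, $\pi^*\mathfrak c$ generates $\mathfrak b$ near $B_D$, and $\pi^*$ induces an isomorphism
\begin{equation}\label{iso}
\C[D\times\C]/\mathfrak c^3\ \cong\ \C[Y_D]/\mathfrak b^3
\end{equation}
taking $\mathfrak c/\mathfrak c^3$ onto $\mathfrak b/\mathfrak b^3$. So there is a regular map $\rho:D\times\C\to\C^q\times\C^{c\times m}$ such that $\rho\circ\pi$ is congruent modulo $\mathfrak b^3$ to the inclusion of $Y_D$.

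Choose an affine Zariski open neighborhood $Y'\subset Y_D$ of $b$ on which $\pi$ is \'etale and on which both $\pi^*\mathfrak c$ and $I_0$ generate $\mathfrak b$; this is possible by (y4). For $x\in Y'$ we can write
$$x=\rho(\pi(x))+\sum_k a_k(x)\,\gamma_k(\pi(x)),$$
with $\gamma_k\in\mathfrak c^3$ and regular vector-valued functions $a_k$ on $Y'$. On $S=Y'\times\C$ define
$$\lambda(x,t)=(L(x),u(x)+t),\qquad J=\lambda^*\mathfrak c,$$
$$\zeta(x,t)=\rho(\lambda(x,t))+\sum_k a_k(x)\,\gamma_k(\lambda(x,t)).$$
Then $\zeta(x,0)=x$ and $\zeta\equiv\rho\circ\lambda \bmod J^3$.

Let us check the assumptions of Lemma \ref{correct}. By (y2) and (\ref{iso}), the pullback of $I$ under $\rho$ generates $\mathfrak c$ modulo $\mathfrak c^3$. This gives (1). By (\ref{iso}) again, the components of $\Phi\circ\rho$ belong to $\mathfrak c^3$. So those of $\Phi\circ\zeta$ belong to $J^3$, and they vanish for $t=0$. The map $(\lambda,t):S\to(D\times\C)\times\C$ is \'etale, hence flat, and therefore $J^3\cap(t)=tJ^3$. This gives (2). Finally, a zero of $I_0$ in $Y'$ lies in $B$, which gives (3).

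The lemma yields a regular map $s:S\to Y$ with $s\equiv\zeta\bmod tJ$. In particular $s(x,0)=x$, so $s$ is a local spray at $b$. Moreover $s\equiv\rho\circ\lambda$ modulo $J^3+tJ$, and this ideal lies in the square of the maximal ideal of $(b,0)$. The velocity of $s$ is thus
$$d\rho_{\pi(b)}(0,\ldots,0,1)=(d\pi_b)^{-1}(0,\ldots,0,1),$$
which spans $\ker L\cap T_bY$.\qed

\noindent\textit{Proof of Theorem \ref{main}.} Choose a Stein domain $U_1$ meeting $X$ with $\Omega_0\Subset U_1\Subset\Omega$. Let $U\Subset\Omega$ be a domain such that (N) holds for $K=\overline{U_1}$. Take $\phi:U\to M$ and $Z$ from Lemma \ref{present}, and construct $Y,B,\iota$ as in part 2. Then $(\iota\circ\phi)^*B=X\cap U$. By (y3), the map $\iota\circ\phi$ is null-homotopic on $U\setminus X$. By (N), it is null-homotopic on $U_1$. In view of Proposition \ref{spray}, Lemma \ref{factor} applies to $\iota\circ\phi|_{U_1}$ and gives $V$ and $\psi$.\qed

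\noindent\textit{Proof of Theorem \ref{approx}.} Let $\Omega_0\Subset\Omega$ be open, and let $P\subset\Omega$ be a polynomially convex compact set containing it. Apply Theorem \ref{main} in a neighborhood of $P$. By the Oka--Weil Theorem, $\psi$ is the uniform limit on $P$ of polynomial maps $\psi_\nu$. The set
$$\{(x,v)\in\C^n\times\C^N:\psi_\nu(x)+v\in V\}$$
is isomorphic to $\C^n\times V$, so its generic fiber over $\C^N$ is empty or of pure dimension $n-p$. After adding to $\psi_\nu$ a small generic constant, we may assume that $X_\nu=\psi_\nu^{-1}(V)$ has pure codimension $p$ in $\C^n$. By Lemma \ref{stab}, the sets $X_\nu$ converge to $X$ in $\Omega_0$. The last assertion follows from Corollary \ref{iness}.\qed

\subsection{Accuracy of approximation}\label{secrate}

Theorem \ref{main} transfers the Bernstein--Walsh--Siciak Theorem from functions to sets.

\begin{theorem}\label{rate}
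Let $X$ be an inessential analytic subset of pure codimension $p$ of a Runge domain $\Omega\subset\C^n$, and let $K\subset\Omega$ be compact. There are $C>0$ and $\theta\in(0,1)$ such that, for every large $d$, some algebraic set $X_d\subset\C^n$ of pure codimension $p$, defined by polynomials of degree at most $d$, satisfies
$$\mathrm{dist}(x,X)\leq C\theta^d\ \text{ for }x\in X_d\cap K,\qquad \mathrm{dist}(x,X_d)\leq C\theta^d\ \text{ for }x\in X\cap K.$$
\end{theorem}
\textit{Proof.} Let $P\subset\Omega$ be a polynomially convex compact neighborhood of $K$. Take $\psi$ and $V$ from Theorem \ref{main} in a neighborhood of $P$, and let $Q$ be a tuple of generators of the ideal of $V$. By \cite{Si}, there are polynomial maps $\psi_d$ of degree at most $d/\deg Q$ with $\sup_P|\psi_d-\psi|<\varepsilon_d$, where $\varepsilon_d$ decreases geometrically. As above, we may assume that $X_d=\psi_d^{-1}(V)$ has pure codimension $p$. For complex $t$ with $|t|<2$ put $\psi_{d,t}=\psi+t(\psi_d-\psi)$. There is a constant $C_1$ such that
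\begin{equation}\label{small}
x\in P,\ \ \psi_{d,t}(x)\in V\quad\Longrightarrow\quad|Q(\psi(x))|\leq C_1\varepsilon_d.
\end{equation}

By compactness and (\ref{small}), it suffices to prove the estimates near a point $a\in X\cap K$. Choose linear coordinates $x=(x',x'')\in\C^{n-p}\times\C^p$ and a polydisc in $P$, centered at $a$, in which $X$ is a $k$-sheeted branched cover with fibers $\alpha_1(x'),\ldots,\alpha_k(x')$. The coefficients of the polynomial $\prod_i\langle\xi,x''-\alpha_i(x')\rangle$ in $\xi\in\C^p$ are holomorphic in $x$ and vanish on $X$. Hence they belong to the ideal generated by $Q\circ\psi$. The norm of a product of $k$ linear forms is comparable with the product of their norms. So, in a smaller polydisc,
$$\min_i|x''-\alpha_i(x')|^k\leq C_2|Q(\psi(x))|.$$
Put $\delta=(C_1C_2\varepsilon_d)^{1/k}$. By (\ref{small}), if $x$ is in this polydisc and $\psi_{d,t}(x)\in V$, then $x''$ lies within $\delta$ of some $\alpha_i(x')$. For $t=1$ this is the first estimate.

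Now let $x_0\in X$ be close to $a$. Among the spheres in $\C^p$ with center $x_0''$ and radii $3\delta,6\delta,\ldots,3(k+1)\delta$, there is one at distance greater than $\delta$ from all the $\alpha_i(x_0')$. Let $\beta$ be the open ball that it bounds. For large $d$, the analytic set
$$\{(x'',t):x''\in\beta,\ |t|<2,\ \psi_{d,t}(x_0',x'')\in V\}$$
has proper, hence finite, projection to the disc $|t|<2$. It contains $(x_0'',0)$, and its dimension is at least $1$ at every point because $V$ has pure codimension $p$. So the projection is surjective. Taking $t=1$, we get a point of $X_d$ within $3(k+1)\delta$ of $x_0$.\qed

\subsection{Submanifolds}\label{secsmooth}

Let $MU(p)$ be the Thom space of the universal complex vector bundle of rank $p$. A closed complex submanifold $X\subset\Omega$ of codimension $p$ has a Pontryagin--Thom map $\tau_X:\Omega\to MU(p)$, defined up to homotopy. It collapses the complement of a tubular neighborhood of $X$ and classifies the normal bundle. It is null-homotopic on $\Omega\setminus X$. If a holomorphic map $\phi$ is transverse to a submanifold $B$ and $X=\phi^{-1}(B)$, then $\tau_X$ is homotopic to $\tau_B\circ\phi$.

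\begin{theorem}\label{smooth}
A closed complex submanifold $X$ of codimension $p$ of a Runge domain $\Omega\subset\C^n$ is a limit of nonsingular algebraic subsets of $\C^n$ if and only if $\tau_X$ is null-homotopic on every compact subset of $\Omega$. This condition holds if $X$ is inessential, in particular if $\Omega$ is contractible or $2p\geq n$.
\end{theorem}

We need transversality on all of $\C^n$. The following lemma is a case of the transversality theorem of \cite{AFKKZ}, combined with an observation of Gromov and Winkelmann. We include the short argument.

\begin{lemma}\label{transv}
Let $V\subset\C^N$ be algebraic of pure codimension $p\geq1$ and put $O=\C^N\setminus\mathrm{Sing}(V)$. Every polynomial map $\chi:\C^n\to O$ is a locally uniform limit of polynomial maps $\C^n\to O$ transverse to $V$.
\end{lemma}
\textit{Proof.} Apply (P) to $\Sigma=\mathrm{Sing}(V)$. The shears $z\mapsto z+th(z)v$ are automorphisms of $O$, and finitely many of the fields $hv$ span every tangent space of $O$. Composing these shears, we get a polynomial family $G_t$, $t\in\C^r$, of automorphisms of $O$ such that $G_0=\mathrm{id}$ and $t\mapsto G_t(z)$ is a submersion at $0$ for every $z\in O$. Put
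$$H(x,t_0,\ldots,t_n)=G_{t_n}\circ\cdots\circ G_{t_0}(\chi(x)).$$
At a critical point of $H$, each $t_i$ is a critical point of $t\mapsto G_t(z_i)$, where $z_i$ depends only on $x,t_0,\ldots,t_{i-1}$. So the critical set has codimension at least $n+1$, and its projection to $(\C^r)^{n+1}$ lies in a proper algebraic subset. Over the complement of this subset $H$ is a submersion. By Sard's Theorem, $H(\cdot,t_0,\ldots,t_n)$ is transverse to $V$ for parameters arbitrarily close to $0$.\qed

\noindent\textit{Proof of Theorem \ref{smooth}.} Suppose that nonsingular algebraic sets $X_\nu$ converge to $X$, and let $K\subset\Omega$ be compact. By (c1) and (c2), for large $\nu$ the set $X_\nu$ is, near $K$, the graph of a $C^1$-small section of the normal bundle of $X$. Shrinking this section to zero shows that $\tau_X$ and $\tau_{X_\nu}$ are homotopic on $K$. The latter map is defined on $\C^n$, so it is null-homotopic.

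For the converse, let $G$ be the affine algebraic manifold of idempotent $k\times k$ matrices of rank $p$. Let $E=\{(\Pi,v)\in G\times\C^k:\Pi v=v\}$, and identify $G$ with the zero section. The manifold $G$ is a bundle of affine spaces over the Grassmannian, and $E$ is the pullback of the tautological bundle. Take $k$ so large that the classifying map $G\to BU(p)$ of $E$ is $(2n+3)$-connected and that the normal bundle of the Stein manifold $X$ is a holomorphic direct summand of $X\times\C^k$. The Docquier--Grauert tubular neighborhood theorem (see \cite{F2}, Chapter 3) then gives a holomorphic map $\phi_0$ from a neighborhood of $X$ to $E$ with $\phi_0^*G=X$.

Apply the construction of part 2 to $(M,Z)=(E,G)$, with $q$ so large that $\C^q\setminus Z$ is $(2n+2)$-connected. Here $B$ is nonsingular. By Cartan's Theorem B, there is a holomorphic map $\zeta:\Omega\to\C^q\times\C^{c\times m}$ congruent to $\iota\circ\phi_0$ modulo $\II_X^3$. Lemma \ref{correct}, with $S=\Omega$, $J=\II_X$ and $t=1$, gives a holomorphic map $\phi:\Omega\to Y$ such that $\phi^*B=X$. By Lemma \ref{stab} it is transverse to $B$, so $\tau_X$ is homotopic to $\tau_B\circ\phi$.

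The manifold $B$ is a vector bundle over $\iota(G)$, and its normal bundle in $Y$ restricts to $E$ on $\iota(G)$. By (y1), $Y\setminus B$ is $(2n+2)$-connected. Hence $Y$ is simply connected, and by the Thom isomorphism $\tau_B$ induces isomorphisms
$$\tilde H_j(Y)\cong H_j(Y,Y\setminus B)\cong\tilde H_j(MU(p)),\qquad j\leq2n+2.$$
By Whitehead's Theorem, $\tau_B$ induces isomorphisms of $\pi_j$ for $j\leq2n+1$. Since $\dim_{\mathbf R}\Omega=2n$, the assumption on $\tau_X$ implies that $\phi$ is null-homotopic on every relatively compact domain in $\Omega$.

Let $P\subset\Omega$ be a polynomially convex compact set. Proposition \ref{spray} and Lemma \ref{factor} give $V$, $\Lambda$ and a holomorphic map $\psi$ from a neighborhood of $P$ to $\Lambda$, with $\psi^*V=X$ there and $\Lambda\cap\mathrm{Sing}(V)=\emptyset$. Approximate $\psi$ on $P$ by polynomial maps $\C^n\to\Lambda$, and perturb these by Lemma \ref{transv}. The preimages of $V$ are nonsingular algebraic sets of codimension $p$. By Lemma \ref{stab} they converge to $X$ in the interior of $P$.

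The last assertion of the theorem follows from (N) and Corollary \ref{iness}.\qed

The map $\tau_X$ determines the complex cobordism class $[X]\in MU^{2p}(\Omega)$. This class obstructs approximation even by singular algebraic sets.

\begin{corollary}\label{cob}
Let $X$ be a closed complex submanifold of codimension $p$ of a Runge domain $\Omega\subset\C^n$. If $X$ is a limit of algebraic sets, then $[X]$ vanishes on every compact polyhedron in $\Omega$. If $4p>n$, the converse holds, and the algebraic sets can be chosen nonsingular.
\end{corollary}
\textit{Proof.} Let algebraic sets $X_\nu$ converge to $X$ and let $K$ be a compact polyhedron. For large $\nu$, the set $X_\nu$ is nonsingular near $K$, and as above its class on $K$ equals $[X]$. Take a resolution of $X_\nu$ which is an isomorphism over $\mathrm{Reg}(X_\nu)$. It is a proper holomorphic map from a manifold to $\C^n$, so it defines an element of $MU^{2p}(\C^n)=0$ (see \cite{Q}). This element restricts to $[X]$ on $K$.

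By the Freudenthal Suspension Theorem, and since $BU(p)\to BU$ is $(2p+1)$-connected, the map from $MU(p)$ to the space representing $MU^{2p}$ is $(4p-1)$-connected. Its homotopy fiber is thus $(4p-2)$-connected. If $[X]$ vanishes on a compact polyhedron $K'$, then $\tau_X|_{K'}$ lifts to this fiber. For $4p-1\geq n$, Lemma \ref{obstr} with $k=4p-1$ shows that $\tau_X$ is null-homotopic on compact sets, and Theorem \ref{smooth} applies.\qed

\subsection{Examples}\label{secex}

The first example shows that the bound $2p\geq n$ cannot be improved. The second shows that vanishing of the ordinary cohomology class of $X$ is not sufficient for approximation.

\begin{example}\label{ex1}\em
Let $2p<n$. The Runge domain $\Omega=\{z\in\C^n:|z_1\cdots z_n-1|<1\}$ is biholomorphic to the product of $(\C^*)^{n-1}$ and a disc. So it carries a holomorphic line bundle $L$ with $c_1(L)^p\neq0$ in $H^{2p}(\Omega,\mathbf R)$. The zero set $X$ of a generic section of $L^{\oplus p}$ is a submanifold of codimension $p$ with this class. Hence $\int_X\alpha\neq0$ for some closed form $\alpha$ with compact support in $\Omega$. The integral of $\alpha$ over any algebraic subset of $\C^n$ of pure codimension $p$ is zero, because the current of integration is exact. Thus $X$ is not a limit of algebraic sets.
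\end{example}

\begin{example}\label{ex2}\em
The Stein domain $\Omega_1=\{z\in\C^7:|z_1^2+\cdots+z_7^2-1|<1\}$ deformation retracts onto the sphere $S^6\subset\mathbf R^7$. By Grauert's Oka principle it carries a holomorphic bundle $E$ of rank $3$ with $c_3(E)\neq0$. A generic homomorphism $u:\OO^2\to E$ is transverse to the rank strata. It does not vanish on $S^6$, since vanishing is a condition of real codimension $12$. As $S^6$ is polynomially convex, it has a Runge neighborhood $\Omega\subset\Omega_1$ on which $u$ has no zeros.

The set $X\subset\Omega$ where $u$ has rank one is a submanifold of codimension $2$. Its class in $H^4(\Omega,\Z)$ is $c_2(E)$, which is zero because $H^4(\Omega_1,\Z)=0$. The bundle $\det E$ is trivial, so on $\Omega$ there is an exact sequence
$$0\to\OO^2\to E\to\II_X\to0.$$
Therefore $[\OO_X]=3-[E]$ is nonzero in the topological $K$-theory of $S^6$. This element is the image of $[X]$ under the Conner--Floyd map from complex cobordism to $K$-theory. By Corollary \ref{cob}, $X$ is not a limit of algebraic sets.
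\end{example}

\end{document}
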